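# The Alperin–McKay conjecture for blocks of maximal defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cabanes and Späth verified the inductive Alperin–McKay condition with respect to Sylow subgroups for the simple groups of type A. We verify it for every finite simple group and every prime. Consequently the Alperin–McKay conjecture holds for all blocks of maximal defect of all finite groups, in particular for all principal blocks.

## 1. Introduction

The Alperin–McKay (AM) conjecture says that an $\ell$-block and its Brauer correspondent have equally many characters of height zero. Späth [Sp13] reduced it to an inductive condition on simple groups. Cabanes and Späth [CS15] proved this condition, with respect to Sylow subgroups, for $\mathrm{PSL}_n(q)$ and $\mathrm{PSU}_n(q)$. The strongest related results I know are these.

* The inductive condition holds for all blocks in type A when $\ell\ge5$ (Brough–Späth [BS], Ruhstorfer [Ru22]).
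* For $\ell=2$ the conjecture holds for blocks of maximal defect (Brough–Ruhstorfer [BR]) and indeed for all blocks (Ruhstorfer [Ru25]).
* For odd $\ell$ the condition is known for cyclic defect groups [KS] and for particular families [Sp13, CS13, SF, CSS].
* For abelian defect groups, the numerical conjecture follows by [KR] from the blockwise Alperin weight conjecture, proved in the preprint [OAI].
* Cabanes and Späth [CS26] completed the proof of the McKay conjecture. This is the *sum* of the AM equalities over all blocks of maximal defect.

To my knowledge, for odd $\ell$ the AM conjecture was open even for principal blocks. We prove the following.

**Theorem A.** *Let $S$ be any non-abelian finite simple group and $\ell$ any prime dividing $|S|$. The inductive AM condition holds for $S$ with respect to its Sylow $\ell$-subgroups.*

**Theorem B.** *Let $X$ be a finite group and $P\in\mathrm{Syl}_\ell(X)$. Every block of $X$ with defect group $P$ has as many height zero characters as its Brauer correspondent. In particular, the number of irreducible characters of $\ell'$-degree in the principal block of $X$ equals the number of conjugacy classes of $N_X(P)/P'O_{\ell'}(N_X(P))$.*

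Theorem B follows from Theorem A by the reduction [CS15, Prop. 2.5]. The new content is for odd $\ell$.

We start from the results behind the McKay theorem and supply the block theory. Section 2 turns the block conditions into one congruence on the centraliser of $P$. Section 3 derives that congruence from Lusztig restriction, with no assumption that $\ell$ is good. Section 4 treats the main obstacle. In type D, diagonal automorphisms can move blocks, and the characters paired in the McKay proof need not lie in corresponding blocks.

The preprint [OAI] is used only for the single pair $(S,\ell)=({}^2E_6(2),5)$, to avoid a finite character table computation.

## 2. Congruent characters

Let $\mathcal O$ be the localisation of the algebraic integers at a maximal ideal containing $\ell$. Let $k$ be its residue field, $x\mapsto x^*$ the reduction map, and $\equiv$ equality in $k$.

Let $G\trianglelefteq A$ be finite groups and $P\in\mathrm{Syl}_\ell(G)$. Let $N_G(P)\le M\le G$, with $M$ normalised by $N_A(P)$. Put $H=MN_A(P)$ and $C=C_A(P)$, so that $A=GH$ and $G\cap H=M$. For characters $\chi$ of $A$ and $\psi$ of $H$ of $\ell'$-degree, write
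$$\chi\approx\psi\quad\text{if}\quad \chi(x)/\chi(1)\equiv\psi(x)/\psi(1)\ \text{ for all }x\in C.$$
The case $A=G$ is allowed.

The algebra $R=(kC)^{N_G(P)}$ is graded by $A/G$, with components $R_a$. Let $\omega_\chi:R\to k$ be the restriction of the linear map $x\mapsto(\chi(x)/\chi(1))^*$, and define $\omega_\psi$ likewise. The next three lemmas are an elementary form, for maximal defect, of Dade's theory of block extensions [Da].

**Lemma 2.1.** *Suppose that $\chi_G$ and $\psi_M$ are irreducible.*

(a) *The maps $\omega_\chi,\omega_\psi$ are algebra homomorphisms, and they are equal if and only if $\chi\approx\psi$.*

(b) *If $\chi\approx\psi$, then $\mathrm{bl}(\psi_{J\cap H})^J=\mathrm{bl}(\chi_J)$ for all $G\le J\le A$. The converse holds when $A=G$.*

*Proof.* For $x\in C$, Sylow's theorem in $C_G(x)$ gives $x^G\cap C=x^{N_G(P)}$, a set of $\ell'$-size. So the Brauer homomorphism $\mathrm{Br}:(kA)^G\to R$ is surjective.

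By Schur's lemma, the sum $K^+$ of a $G$-orbit $K\subseteq A$ acts in $\chi$ as the scalar $\sum_{y\in K}\chi(y)/\chi(1)$. Counting $P$-orbits on $K$ shows that the resulting homomorphism $(kA)^G\to k$ is $\omega_\chi\circ\mathrm{Br}$. The same applies to $M\trianglelefteq H$, and (a) follows.

For a class $K$ of $J$, the central character of $\chi_J$ at $K^+$ reduces to $\omega_\chi((K\cap C)^+)$. That of $\psi_{J\cap H}$ at $(K\cap H)^+$ reduces to $\omega_\psi((K\cap C)^+)$. When $A=G$, the elements $(K\cap C)^+$ span $R$. This gives (b). ∎

**Lemma 2.2.** *Suppose moreover that $\chi_G\approx\psi_M$. Then $\Sigma=\{a:\omega_\chi(R_a)\neq0\}$ is a subgroup of $CG/G$, and $\omega_\psi(R_a)=0$ for $a\notin\Sigma$. There is a homomorphism $\varepsilon:\Sigma\to k^\times$ with $\omega_\chi=\varepsilon(a)\omega_\psi$ on $R_a$ for $a\in\Sigma$.*

*Proof.* Let $n=|A:G|$ and $u,v\in R_a$. The two homomorphisms agree on $R_1$, which contains $u^n$ and $vu^{n-1}$. So they vanish on the same homogeneous elements, and the ratio $\omega_\chi(u)/\omega_\psi(u)$, when defined, depends only on $a$. It is multiplicative. ∎

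**Lemma 2.3.** *Let $\ell$ be odd and $A/G=\{1,a\}$ have order 2. Let $\chi\in\mathrm{Irr}_{\ell'}(G)$ and $\psi\in\mathrm{Irr}_{\ell'}(M)$ satisfy $\chi\approx\psi$. Suppose $\omega_\psi(v^2)\ne0$ for some $v\in R_a$. Then $a$ fixes $\chi$ and $\psi$, and $\approx$ is a bijection between their two extensions to $A$ and to $H$.*

*Proof.* Lift $v$ to $w\in(\mathcal OA)^G$ supported on $A\setminus G$. Then $w^2\in Z(\mathcal OG)$ acts invertibly in $\chi$, so $we_\chi\ne0$, where $e_\chi$ is the central idempotent of $\chi$. Since $e_\chi w=we_\chi=e_{\chi^a}w$, we get $\chi^a=\chi$. Likewise $\psi^a=\psi$.

For any two extensions, Lemma 2.2 applies with $a\in\Sigma$ and $\varepsilon(a)=\pm1$. Changing one extension changes this sign. ∎

### The inductive condition

Now let $G$ be quasisimple, $\Gamma=\mathrm{Aut}(G)_P$, and $N_G(P)\le M<G$ with $M$ stable under $\Gamma$.

For the universal cover $G$ of $S$, the condition of Theorem A [CS15, Def. 2.1] asks for such an $M$ and a $\Gamma$-equivariant bijection $\Theta:\mathrm{Irr}_{\ell'}(G)\to\mathrm{Irr}_{\ell'}(M)$. The bijection must respect characters of $Z(G)$ and block induction. Moreover, for each $\chi$, with $\bar G=G/(Z(G)\cap\ker\chi)$, there must be:

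* a group $\bar A\trianglerighteq\bar G$ with $C_{\bar A}(\bar G)=Z(\bar A)$ and $\bar A/Z(\bar A)\cong\mathrm{Aut}(G)_\chi$;
* extensions of $\chi$ to $\bar A$ and of $\Theta(\chi)$ to $\bar MN_{\bar A}(\bar P)$ that lie over the same character of $Z(\bar A)$ and satisfy the block equalities of Lemma 2.1(b).

A **link** for $\chi\in\mathrm{Irr}_{\ell'}(G)$ and $\psi\in\mathrm{Irr}_{\ell'}(M)$ is a triple $(A,\hat\chi,\hat\psi)$ of the following kind. The finite group $A\trianglerighteq G$ induces exactly $\mathrm{Aut}(G)_\chi$. The characters $\hat\chi$ and $\hat\psi$ extend $\chi$ and $\psi$ to $A$ and $H$, and $C_A(G)$ acts by the same scalars in both. The link is **congruent** if $\hat\chi\approx\hat\psi$.

A central isomorphism $\ge_c$ of character triples yields a link, on passing to the central extension defined by the common factor set [Na, Chs. 5, 10]. So by [CS26, Thm B], for $M=N_G(P)$ there is always a $\Gamma$-equivariant bijection whose pairs have links.

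**Lemma 2.4.** *A $\Gamma$-equivariant bijection whose pairs have congruent links satisfies all the requirements above.*

*Proof.* Block induction is respected by Lemma 2.1. Put $\bar A=A/(C_A(G)\cap\ker\hat\chi)$. Since $G$ is perfect, $C_{\bar A}(\bar G)$ is the image of $C_A(G)$, which is central. By Lemma 2.1 it remains to see that $\hat\chi\approx\hat\psi$ persists in $\bar A$.

It suffices to test $\ell'$-elements of $C_{\bar A}(\bar P)$. Such an element lifts to an $\ell'$-element $x\in N_A(P)$ acting trivially on $P/(P\cap Z(G))$. By transfer, $P\cap Z(G)\le P'$. Hence $x$ centralises $P$. ∎

For fixed $M$, the requirements can be checked separately on each $\Gamma$-orbit of characters of $Z(G)$. In doing so we may factor out a characteristic central subgroup on which these characters are trivial.

The next lemma corrects a link by a linear character, as is done in [CS15, Lemma 3.2] and [BS].

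**Lemma 2.5.** *Let $(A,\hat\chi,\hat\psi)$ be a link with $\chi\approx\psi$, and put $U=\mathrm{Out}(G)_\chi$. There is a congruent link if either*

(i) *the image of $C_A(P)$ in $U$ meets $[U,U]$ in an $\ell$-group, or*

(ii) *$\hat\chi(x)/\chi(1)\equiv\hat\psi(x)/\psi(1)$ for all $x\in C_A(P)$ with image in $[U,U]$.*

*Proof.* The homomorphism $\varepsilon$ of Lemma 2.2 is defined and trivial on $C_A(G)G/G$. So it descends to the image $\bar\Sigma$ of $\Sigma$ in $U$. Either hypothesis makes it trivial on $\bar\Sigma\cap[U,U]$. It is therefore the restriction of $\mu^*$ for some linear character $\mu$ of $U$. Replace $\hat\psi$ by $\hat\psi\mu_H$. ∎

**Corollary 2.6.** *The requirements hold if $C_G(P)=Z(P)Z(G)$ and the image of $C_{\mathrm{Aut}(G)}(P)$ in $\mathrm{Out}(G)$ meets $\mathrm{Out}(G)'$ in an $\ell$-group.*

*Proof.* Take the bijection from [CS26, Thm B]. Paired characters lie over the same character of $Z(G)$, so they are congruent. Apply Lemma 2.5(i). ∎

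**Corollary 2.7.** *Let $\ell\nmid2|Z(G)|$ and $\nu\in\mathrm{Irr}(Z(G))$. Let $G\trianglelefteq A$ with $C_A(G)=Z(G)$ and $A/G=\mathrm{Out}(G)_\nu$ of order at most 2. If the AM equality holds for the blocks of maximal defect of $G$ and $A$ over $\nu$, then the requirements hold over the orbit of $\nu$, with $M=N_G(P)$.*

*Proof.* Suppose $|A:G|=2$, and let an $A$-stable block of $G$ have $f$ invariant and $g$ non-invariant characters of $\ell'$-degree. Then $2f+g/2$ irreducible characters of $A$ lie over them. By the hypothesis and the Harris–Knörr theorem, the Brauer correspondent has the same $f$ and $g$.

So in all cases there is an equivariant bijection respecting blocks. Its pairs satisfy $\chi\approx\psi$ by Lemma 2.1. Any extensions to their stabilisers in $A$ and $N_A(P)$ form a link, and Lemma 2.5(i) applies. ∎

## 3. Groups of Lie type

Let $\mathbf G$ be simple and simply connected, not of type A. Let $F$ be a Frobenius endomorphism for an $\mathbb F_q$-structure, with $G=\mathbf G^F$ quasisimple. Let $\ell\nmid2q$, and assume that the Sylow $\ell$-subgroups of $G$ are non-cyclic. We exclude $G=\mathrm{Sp}_4(2^f)$, and we exclude $G=G_2(q)$ when $\ell=3$.

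**Theorem 3.1.** *Under these assumptions there is, for a suitable $M$, a $\Gamma$-equivariant bijection whose pairs have congruent links.*

The proof occupies Sections 3 and 4.

### Notation and quoted results

Take a regular embedding $\mathbf G\le\tilde{\mathbf G}$ and the group $E$ of field and graph automorphisms as in [CS26]. With $\tilde G=\tilde{\mathbf G}^F$ and $\Delta=\tilde G/GZ(\tilde G)$, we have
$$C_{\tilde G\rtimes E}(G)=Z(\tilde G),\qquad \mathrm{Out}(G)=\Delta\rtimes E,\qquad|\Delta|\le4.$$
The group $E$ is abelian, except in untwisted type $D_4$, where it is the direct product of a cyclic group and $\mathfrak S_3$.

Let $d$ be the order of $q$ modulo $\ell$ and $\mathbf S$ a Sylow $d$-torus of $\mathbf G$. Put $\mathbf L=C_{\mathbf G}(\mathbf S)$ and $\tilde{\mathbf L}=C_{\tilde{\mathbf G}}(\mathbf S)$, with fixed points $L$ and $\tilde L$. Let $N,\tilde N,\hat N$ be the normalisers of $\mathbf S$ in $G,\tilde G,GE$.

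By [Ma, Thm 5.14] and [CS13, §2], we can choose $P$ so that $N_{\tilde GE}(P)$ normalises $\mathbf S$. We take $M=N$. Then $\mathrm{Out}(G)$ acts on $\mathrm{Irr}(N)$, and $Q=O_\ell(\mathbf S^F)$ is contained in $P$.

Since $P$ is non-cyclic, the lists of regular numbers and minimal $d$-split Levi subgroups ([BMM], [GM, §3.5]) give the following.

> $\mathbf L$ is a torus in types $G_2$, ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_8$ and untwisted $D_4$. In type $E_7$ it is a torus or has type $A_1^3$.

Call $\chi\in\mathrm{Irr}(G)$ **split** if $\mathrm{Out}(G)_\chi=\Delta_\chi E_\chi$ and $\chi$ extends to $GE_\chi$. Call $\psi\in\mathrm{Irr}(N)$ **split** if $\mathrm{Out}(G)_\psi=\Delta_\psi E_\psi$ and $\psi$ extends to $\hat N_\psi$.

We use three results from the proof of the McKay conjecture. They are the conditions $\mathbf A(\infty)$, $\mathbf A(d)$ and $\mathbf B(d)$ [CS13, MS, CS17b, CS19, Sp25, CS26], together with Lusztig's multiplicity-freeness theorem and the resulting equivariant form [CS17a, §6] of Malle's bijection.

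**(M1)** Every $\Delta$-orbit on $\mathrm{Irr}_{\ell'}(G)$ or $\mathrm{Irr}_{\ell'}(N)$ contains a split character.

**(M2)** All characters in these two sets extend to their stabilisers in $\tilde G$ and $\tilde N$ respectively.

**(M3)** There is a bijection
$$\tilde\Theta:\mathrm{Irr}(\tilde G\mid\mathrm{Irr}_{\ell'}(G))\to\mathrm{Irr}(\tilde N\mid\mathrm{Irr}_{\ell'}(N))$$
which is $\mathrm{Irr}(\tilde G/G)\rtimes\hat N$-equivariant and preserves characters of $Z(\tilde G)$. It has the following form. Let $\tilde\chi$ have Jordan parameters $(s,\rho)$, where $s\in\tilde L^*$. Let $\rho$ lie in the $d$-Harish-Chandra series of $(C_{\tilde{\mathbf L}^*}(s),\lambda)$, labelled by the character $\eta$ of the relative Weyl group. Then
$$\tilde\Theta(\tilde\chi)=\mathrm{Ind}_{\tilde N_\xi}^{\tilde N}(\hat\xi\eta),$$
where $\xi\in\mathrm{Irr}(\tilde L)$ has Jordan parameters $(s,\lambda)$ and $\hat\xi$ extends $\xi$ to $\tilde N_\xi$.

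### The congruence

**Lemma 3.2.** *We have $C^\circ_{\mathbf G}(Q)=\mathbf L$ and $C_{\tilde G}(Q)=\tilde L$. In untwisted type $D_4$, every element of $\tilde G\rtimes\mathfrak S_3$ centralising $Q$ lies in $\tilde G$.*

*Proof.* We first show that an algebraic automorphism $\alpha$ of $\mathbf S$ of finite order, commuting with $F$ and trivial on $Q$, is trivial. The cocharacter lattice $Y$ of $\mathbf S$ is a $\mathbb Z[\zeta_d]$-module on which $F$ acts as $q\zeta_d$, and $\mathbf S^F\cong Y/(F-1)Y$. Since $d\mid\ell-1$, the prime ideal $\mathfrak l=(\ell,q\zeta_d-1)$ is unramified of degree one. The $\mathfrak l$-adic completion of $Y$ is thus a $\mathbb Z_\ell$-lattice containing $Y$, whose reduction modulo $\ell$ is a quotient of $Q$. As $\ell$ is odd, Minkowski's lemma gives $\alpha=1$.

Let $\mathbf H=C^\circ_{\mathbf G}(Q)$, a reductive group with Sylow $d$-torus $\mathbf S$. By the above, $N_{\mathbf H^F}(\mathbf S)/C_{\mathbf H^F}(\mathbf S)$ is trivial. This quotient is a reflection group with one degree $\ge2$ for each factor $\Phi_d$ of the order polynomial of $[\mathbf H,\mathbf H]$ (see [BM, EM]). So there is no such factor. Hence $\mathbf S$ is central in $\mathbf H$, and $\mathbf H=\mathbf L$.

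An element of $\tilde G$, or of $\tilde G\rtimes\mathfrak S_3$, that centralises $Q$ normalises $\mathbf L$. It therefore normalises $\mathbf S$, and so centralises $\mathbf S$. In untwisted type $D_4$ we have $d\in\{1,2,4\}$ and $\mathbf S$ is a maximal torus, so the element induces an inner automorphism of $\mathbf G$. ∎

**Lemma 3.3.** *Let $\mathbf H$ be connected reductive in characteristic different from $\ell$, with a Steinberg endomorphism $F$. Let $\mathbf K$ be an $F$-stable Levi subgroup with $\mathbf K=C^\circ_{\mathbf H}(D)$ for some $\ell$-group $D\le Z(\mathbf K)^F$. Then every generalised character $\chi$ of $\mathbf H^F$ satisfies*
$$\chi(x)\equiv{}^*R^{\mathbf H}_{\mathbf K}\chi\,(x)\qquad(x\in\mathbf K^F).$$

*Proof.* We use induction on $\dim\mathbf H$. If $D$ is central, then $\mathbf K=\mathbf H$. Otherwise choose a non-central $y\in D$. Put $\mathbf H_1=C^\circ_{\mathbf H}(y)$, and let $\chi'$ be the restriction of $\chi$ to $\mathbf H_1^F$.

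A generalised character takes congruent values at an element and at its $\ell'$-part, so we may assume that $x$ is $\ell$-regular. The semisimple part of $yx$ then has the same connected centraliser in $\mathbf H$ as in $\mathbf H_1$. The character formula for Lusztig restriction [DM, Prop. 12.2] therefore gives the equality in
$${}^*R^{\mathbf H}_{\mathbf K}\chi(x)\equiv{}^*R^{\mathbf H}_{\mathbf K}\chi(yx)={}^*R^{\mathbf H_1}_{\mathbf K}\chi'(yx)\equiv\chi'(yx)\equiv\chi(x).$$
The congruence following the equality is the induction hypothesis. ∎

From now on fix $\tilde\chi$ and $\tilde\psi=\tilde\Theta(\tilde\chi)$.

**Lemma 3.4.** *We have ${}^*R^{\tilde{\mathbf G}}_{\tilde{\mathbf L}}\tilde\chi=\pm\tilde\psi_{\tilde L}$. Hence $\tilde\chi\equiv\pm\tilde\psi$ on $\tilde L$, with a constant sign.*

*Proof.* Lusztig induction from $\tilde{\mathbf L}$ is independent of the parabolic subgroup and commutes, up to sign, with Jordan decomposition. For classical types see [GM, §3.3 and Thm 4.7.2]. In the other types $\tilde{\mathbf L}$ has connected centre and only factors of type A. All its class functions are then uniform, and both claims follow from transitivity and the defining property of Jordan decomposition.

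In particular ${}^*R\tilde\chi$ is $\tilde N$-invariant. Let $\xi'$ be a constituent, with parameters $(s',\lambda')$. Then $s'$ is conjugate to $s$. By conjugacy of Sylow $d$-tori in $C_{\tilde{\mathbf G}^*}(s)$, we may conjugate by $\tilde N$ and assume $s'=s$.

Now $C_{\tilde{\mathbf L}^*}(s)$ is a minimal $d$-split Levi subgroup of $C_{\tilde{\mathbf G}^*}(s)$, so $\lambda'$ is $d$-cuspidal. By [BMM, Thm 3.2], the multiplicity of $\rho$ in the Lusztig induction of $\lambda'$ is $\pm\eta(1)$ if $\lambda'$ is conjugate to $\lambda$, and zero otherwise.

Thus ${}^*R\tilde\chi$ is $\pm\eta(1)$ times the $\tilde N$-orbit sum of $\xi$, which is $\pm\tilde\psi_{\tilde L}$. Lemmas 3.2 and 3.3 give the congruence. ∎

### Constructing links

Let $\chi$ and $\psi$ be irreducible constituents of $\tilde\chi_G$ and $\tilde\psi_N$. By (M2), $J=\tilde G_\chi$ is the common kernel of the characters of $\tilde G/G$ that fix $\tilde\chi$. So (M3) gives $J=G\tilde N_\psi$, that is, $\Delta_\chi=\Delta_\psi$. Let $\chi_1\in\mathrm{Irr}(J)$ and $\psi_1\in\mathrm{Irr}(J\cap\tilde N)$ be the Clifford correspondents of $\tilde\chi$ and $\tilde\psi$. They extend $\chi$ and $\psi$.

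Let $y\in\hat N$ fix both $\chi$ and $\psi$. Let $\mathcal D_1$ afford $\chi_1$, and let $T_y$ be a matrix realising the action of $y$ on $\mathcal D_1|_G$. There is a unique linear character $\mu_y$ of $J/G$ with
$$T_y\mathcal D_1(x)T_y^{-1}=\mu_y(x)\,\mathcal D_1(yxy^{-1})\qquad(x\in J).\tag{1}$$
By (M3) and uniqueness of Clifford correspondents, (1) holds for $\psi_1$ with the same $\mu_y$.

**Lemma 3.5.** *If $\chi$ and $\psi$ are split, they have the same stabiliser in $\mathrm{Out}(G)$. They have a congruent link if in addition either*

(a) *$\chi_1\approx\psi_1$, or*

(b) *$\chi\approx\psi$ and $\mathrm{Out}(G)_\chi$ is abelian.*

*Proof.* The groups $E_\chi$ and $E_\psi$ are the stabilisers in $E$ of the two $\Delta$-orbits, so they agree by (M3).

We follow Späth's construction [Sp12]. Extend $\mathcal D_1|_G$ to a representation $\mathcal D_2$ of $GE_\chi$. Put $\mathcal P(xy)=\mathcal D_1(x)\mathcal D_2(y)$ for $x\in J$ and $y\in\hat N_\psi$. By (1), $\mathcal P$ is a projective representation of $JE_\chi$ with factor set $(xy,x'y')\mapsto\mu_y(x')$. The same construction for $\psi$ has the same factor set, and the same scalars on $Z(\tilde G)$.

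This gives a link in which $A$ is a central extension of $JE_\chi$. The preimage of $J$ has the form $J\times Z$. There the two characters are $\chi_1\times\zeta$ and $\psi_1\times\zeta$, for a single linear character $\zeta$ of $Z$.

Case (b) is now Lemma 2.5(i). For (a), let $x\in C_A(P)$ map into the derived subgroup of $\mathrm{Out}(G)_\chi$. Then $x\in J\times Z$. This is clear if $E$ is abelian, and follows from Lemma 3.2 otherwise. So Lemma 2.5(ii) applies. ∎

To prove Theorem 3.1 it now suffices to find, for every $\tilde\chi$, split constituents $\chi,\psi$ satisfying (a) or (b). Indeed, by (M3) the map $\tilde\Theta$ matches the $\mathrm{Out}(G)$-orbits on $\mathrm{Irr}_{\ell'}(G)$ with those on $\mathrm{Irr}_{\ell'}(N)$. We choose one such pair for each orbit and set $\Theta(\chi^\alpha)=\psi^\alpha$ for $\alpha\in\Gamma$.

Put $m=|\tilde G:J|$, a divisor of $|\Delta|$.

**Case 1: $\mathbf L$ is a torus.** Take any split $\chi$ and $\psi$. Since $\tilde G=G\tilde L$ and $\tilde L$ is abelian, we have $\tilde\chi=m\chi_1$ and $\tilde\psi=m\psi_1$ on $\tilde L\cap J$. This group contains $C_J(P)$. If $\ell\nmid m$, Lemma 3.4 gives (a).

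Otherwise $\ell=m=|\Delta|=3$, and $\mathrm{Out}(G)_\chi\le E$ is abelian. Lusztig restriction commutes with restriction from $\tilde G$ to $G$ and with conjugation by $\tilde L$. So Lemma 3.4 gives $m\,{}^*R^{\mathbf G}_{\mathbf L}\chi=\pm m\psi_L$. Cancelling $m$ and applying Lemma 3.3 gives (b).

**Case 2: $\mathbf L$ is not a torus.** Then $\mathbf G$ has type B, C, D or $E_7$, the group $E$ is abelian, and $|\Delta|$ divides 4. So $\tilde\chi$ and $\tilde\psi$ have $\ell'$-degree, and $\tilde\chi\approx\tilde\psi$ by Lemma 3.4. If $m=1$, this is (a).

Let $m>1$ and choose $\chi$ split. As $|\Delta_\chi|\le2$, the group $\Delta_\chi E_\chi$ is abelian. So we only need a split $\psi$ with $\chi\approx\psi$.

Restricting $\tilde\chi\approx\tilde\psi$ to $C_G(P)$ gives $\sum\omega_{\chi'}=\sum\omega_{\psi'}$, summed over the two $\Delta$-orbits. The multiplicity of $\omega_\chi$ on the left is a power of 2. Distinct algebra homomorphisms to $k$ are linearly independent, so *some* constituent $\psi$ satisfies $\chi\approx\psi$.

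If $\Delta=1$, this $\psi$ is split. If $E_\chi$ is cyclic and centralises $\Delta$, then every $\Delta$-conjugate of a split constituent is split, so again $\psi$ is split. This settles the following cases.

* Types B, C and $E_7$.
* Type $D_n$ with $|\Delta|=2$. Here $G$ is twisted, or $n$ is odd and $q\equiv3\pmod4$. In both situations $E$ is cyclic.
* Type $D_n$ with $|\Delta|=4$ and $\chi$ non-trivial on $\langle z\rangle=\ker(\mathrm{Spin}\to\mathrm{SO})$. Then $E_\chi$ fixes $z$ and a character of $Z(G)$ that is non-trivial on $z$. So it centralises $Z(G)\cong\Delta$. The graph involution $\gamma$ does not centralise $Z(G)$, so $E_\chi$ embeds in the cyclic group $E/\langle\gamma\rangle$.

## 4. The remaining case in type D

We now have $q$ odd, $|\Delta|=4$ and $|\Delta_\chi|\le2$, with $\chi$ split and $\chi\approx\psi$. Both characters are trivial on $z$. We view them as characters of $\Omega=G/\langle z\rangle=\Omega(V)$ and $\bar N=N/\langle z\rangle$, where they remain congruent. Put $\bar L=L/\langle z\rangle$.

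We recall the structure of $\mathrm{Out}(G)$ from [KL, §§2.7–2.8]. The group $\mathrm{SO}(V)$ induces an involution $\delta\in\Delta$, and $\mathrm O(V)/\Omega=\langle\delta,\gamma\rangle$. The two elements $t\in\Delta\setminus\langle\delta\rangle$ are induced by elements with non-square multiplier in the group $\mathrm{CSO}(V)$ of proper similitudes. They satisfy $\gamma^t=\gamma\delta$. Also $[\Delta,E]=\langle\delta\rangle$.

**Lemma 4.1.** *Let $W$ be a non-degenerate quadratic space of even dimension over $\mathbb F_q$, with $q$ odd. Every $\lambda\in\mathrm{Irr}(\mathrm{SO}(W))$ is invariant under $\mathrm{CSO}(W)$ or under $\mathrm O(W)$.*

*Proof.* We use the description of centralisers in [SS, Ch. IV]. Let $g\in\mathrm{SO}(W)$.

Suppose $g$ has a Jordan block of odd size with eigenvalue $\pm1$. Then it stabilises a non-degenerate subspace of odd dimension, so it commutes with an isometry of determinant $-1$.

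Otherwise the centraliser of $g$ in the algebraic special orthogonal group is connected, its reductive part being a product of general linear and symplectic groups. By Lang's theorem, $g$ then commutes with elements of $\mathrm{CSO}(W)$ of every multiplier.

Suppose $\lambda^t\ne\lambda$ for some $t\in\mathrm{CSO}(W)$. Then $\lambda-\lambda^t$ vanishes on elements of the second kind, and the class of each element of the first kind is $\mathrm O(W)$-stable. So $\lambda-\lambda^t$ is $\mathrm O(W)$-invariant, and hence so is $\lambda$. ∎

Write $V=V_1\perp V_2$, where $V_2$ is the fixed space of $\mathbf S$. By the description of minimal $d$-split Levi subgroups [GM, §3.5],
$$C_{\mathrm{SO}(V)}(\mathbf S)=T_1\times\mathrm{SO}(V_2),\qquad N_{\mathrm O(V)}(\mathbf S)=N_1\times\mathrm O(V_2).$$
Here $T_1$ is a maximal torus of $\mathrm{SO}(V_1)$, $N_1\le\mathrm O(V_1)$, and $\dim V_2\ge4$ is even. The order polynomial of $\mathrm{SO}(V_2)$ is prime to $\Phi_d$. So $\mathrm O(V_2)$ is an $\ell'$-group, and it centralises $P$.

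By Lang's theorem, $T_1$ contains an element $s$ of non-trivial spinor norm, and $T_1$ is centralised by a similitude $t_1$ with non-square multiplier in the corresponding maximal torus of $\mathrm{CSO}(V_1)$. Choose $t_2\in\mathrm{CSO}(V_2)$ with the same multiplier. Since $s$ centralises $\bar L$,
$$\psi^\delta=\psi\quad\text{on }\bar L.\tag{2}$$

**Lemma 4.2.** *Form $R$ with respect to $\Omega\trianglelefteq\mathrm O(V)$. Either all $\Delta$-conjugates of $\psi$ agree on $\bar L$, or there are $a\in\{\gamma,\gamma\delta\}$ and $v\in R_a$ with $\omega_\psi(v^2)\ne0$.*

*Proof.* Let $\psi_0$ be an irreducible character of $N_0=N_{\mathrm{SO}(V)}(\mathbf S)=\bar N\langle s\rangle$ lying over $\psi$. By (2), $\psi_0$ is a multiple of $\psi$ on $\bar L$. Let $\lambda$ be a constituent of $\psi_0$ on $\mathrm{SO}(V_2)$. The other constituents are $\mathrm O(V_2)$-conjugate to $\lambda$.

If $\lambda$ is $\mathrm{CSO}(V_2)$-invariant, then $(t_1,t_2)$ fixes every constituent of $\psi_0$ on $T_1\times\mathrm{SO}(V_2)$. Together with (2), this gives the first alternative.

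Otherwise $\lambda$ is $\mathrm O(V_2)$-invariant by Lemma 4.1, so $e_\lambda$ acts as the identity in $\psi_0$. Let $\lambda^\pm$ be the extensions of $\lambda$ to $\mathrm O(V_2)$ and put
$$u=e_{\lambda^+}-e_{\lambda^-}\in Z(\mathcal O[\mathrm O(V_2)]).$$
Then $u$ is supported outside $\mathrm{SO}(V_2)$, and $u^2=e_\lambda$. Write $u=u_1+u_2$ according to the cosets $\gamma$ and $\gamma\delta$. Each $u_i$ is centralised by $N_1\times\mathrm O(V_2)$.

The elements $u_1^2,u_2^2,u_1u_2$ are central in $\mathcal ON_0$. They act in $\psi_0$ by scalars $c_1,c_2,c_3\in\mathcal O$ with
$$c_1+c_2+2c_3=1,\qquad c_3^2=c_1c_2.$$
So $c_i$ is a unit for some $i\in\{1,2\}$. As $u_i^2\in\mathcal O\bar N$, the element $v=u_i^*$ satisfies $\omega_\psi(v^2)=c_i^*\ne0$. ∎

*End of the proof of Theorem 3.1.* In the first alternative, replace $\psi$ by a split conjugate. It is still congruent to $\chi$, because $C_G(P)\le L$.

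In the second alternative, $a$ fixes $\chi$ and $\psi$ by Lemma 2.3. Put $E_0=E_\chi$. Since $a\in\Delta_\chi E_0$, we have $\gamma\in E_0$. As $\gamma$ normalises $\Delta_\chi$, we get $\Delta_\chi\le\langle\delta\rangle$. Choose $t\in\Delta$ with $\psi^t$ split. Its stabiliser is $\Delta_\chi E_0$.

Suppose $\Delta_\chi=1$. Then $a\in E_0$, so $a=\gamma$. Also $\gamma^t$ fixes $\psi^t$, so $\gamma^t\in E_0$. This forces $t\in\langle\delta\rangle$, and $\chi\approx\psi^t$ by (2).

Suppose $\Delta_\chi=\langle\delta\rangle$. We show that $\psi$ itself is split. Its stabiliser is $\langle\delta\rangle E_0$, because $[\Delta,E]=\langle\delta\rangle$. It remains to extend $\psi$ to $\hat N_\psi$, and this is automatic if $E_0$ is cyclic. So assume that $G$ is untwisted and $E_0=\langle\gamma\rangle\times\langle\sigma\rangle$, with $\sigma$ a field automorphism.

The group $X=\mathrm O(V)\rtimes\langle\sigma\rangle$ contains $\Omega\rtimes E_0$, and $X/\Omega$ is abelian. Let $\theta\in\{\chi,\psi\}$ be afforded by $\mathcal D$. For $x,y\in X$ normalising $\mathbf S$, choose matrices $T_x,T_y$ realising their action on $\mathcal D$, and define
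$$T_yT_xT_y^{-1}T_x^{-1}=\beta_\theta(y,x)\,\mathcal D(yxy^{-1}x^{-1}).$$
This is the alternating bicharacter of $X/\Omega$ attached to the cohomology class of $\theta$. The character $\theta$ extends over a subgroup of $X/\Omega$ exactly when $\beta_\theta$ is trivial on that subgroup. Also $\beta_\theta(y,x)=1$ exactly when $y$ fixes the extensions of $\theta$ over $\langle x\rangle$.

We compare $\beta_\chi$ and $\beta_\psi$ at two pairs.

*The pair $(\sigma,a)$.* A representative of $\sigma$ normalising $P$ preserves the bijection between extensions in Lemma 2.3. Hence the signs $\beta_\chi(\sigma,a)$ and $\beta_\psi(\sigma,a)$ agree.

*The pair $(\sigma,\delta)$.* Let $g\in J\cap\tilde N$ induce the same automorphism as $s$, and let $y\in G\sigma\cap\hat N$. Then $ygy^{-1}g^{-1}=hc$, where $h\in N$ is a preimage of $ysy^{-1}s^{-1}$ and $c\in Z(\tilde G)$. Take $T_s=\mathcal D_1(g)$. By (1),
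$$\beta_\chi(\sigma,\delta)=\mu_y(g)\,\tilde\chi(c)/\tilde\chi(1).$$
The same computation applies to $\psi$. It gives the same value, by (1) and (M3).

Since $\gamma\in\langle a,\delta\rangle$, we conclude that $\beta_\psi(\sigma,\gamma)=\beta_\chi(\sigma,\gamma)$. The right side is 1 because $\chi$ is split. So $\psi$ extends to $\hat N_\psi$ and is split. ∎

## 5. Proof of Theorem A

We use the classification of finite simple groups. Let $G$ be the universal cover of $S$. The result is known for $\ell=2$ [BR, Ru25], so let $\ell$ be odd. It is also known for type A [CS15], for cyclic $P$ [KS], for $\mathfrak A_n$ with $n\ge8$ [Sp13], and for $\mathrm{Sp}_4(2^f)$ [SF]. We exclude these cases.

**Defining characteristic.** The centraliser in $\mathrm{Aut}(S)$ of a Sylow $\ell$-subgroup of $S$ is an $\ell$-group [GLS, Cor. 3.1.4]. So Corollary 2.6 applies. In the remaining Lie type cases, $\ell$ is not the defining characteristic.

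**$G_2(q)$ and ${}^2F_4(q^2)$ at $\ell=3$.** Here $P$ is an absolutely irreducible subgroup of a subgroup $\mathrm{SL}_3$ or $\mathrm{SU}_3$, which is the centraliser of its own centre of order 3. So $C_G(P)=Z(P)Z(G)$. As $\mathrm{Out}(G)$ is cyclic, Corollary 2.6 applies.

**Other Suzuki and Ree cases.** Since $P$ is non-cyclic, only ${}^2F_4(q^2)$ with $q^2>2$ and $\ell\ge5$ remains. Here $P$ is abelian and $T=C_G(P)$ is a maximal torus. The equivariant bijection of [Ma, CS13] sends $\chi$ to a character $\psi$ of $N_G(P)$ lying over a constituent of ${}^*R_T^G\chi$. These constituents form one $N_G(P)$-orbit, by Burnside's fusion argument in the dual group. So ${}^*R_T^G\chi$ and $\psi_T$ are integer multiples of the same orbit sum, and Lemma 3.3 gives $\chi\approx\psi$. As $Z(G)=1$ and $\mathrm{Out}(G)$ is cyclic, links exist and Lemma 2.5(i) applies.

**Non-exceptional Schur multiplier.** All other such groups of Lie type are covered by Theorem 3.1 and Lemma 2.4.

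**Exceptional Schur multiplier.** The remaining pairs are listed below, with the order of the torus $L\le\mathbf G^F$. By Lemma 3.2, $L$ contains the centraliser of a Sylow $\ell$-subgroup of $\mathbf G^F$.

| $S$ | $\ell$ | order of $L$ |
|---|---|---|
| $\mathrm{Sp}_6(2)$ | $3$ | $3^3$ |
| $\Omega_8^+(2)$ | $3,\ 5$ | $3^4,\ 5^2$ |
| $G_2(4)$ | $5$ | $5^2$ |
| $F_4(2)$ | $3,\ 5,\ 7$ | $3^4,\ 5^2,\ 7^2$ |
| ${}^2E_6(2)$ | $3,\ 5,\ 7$ | $3^6,\ 3^2\cdot5^2,\ 3\cdot7^2$ |

Corollary 2.6 applies to the first four rows. There $\mathrm{Out}(S)$ is abelian, except for $\Omega_8^+(2)$, where we use the last assertion of Lemma 3.2. It also applies to ${}^2E_6(2)$ at $\ell=3$, since $\mathrm{Out}(S)=\mathfrak S_3$.

Let $S={}^2E_6(2)$ and $\ell\in\{5,7\}$, so that $Z(G)=2^2\times3$. Characters trivial on $2^2$ are covered by Theorem 3.1, whose local subgroup is here the Sylow normaliser. Every other central character has stabiliser of order at most 2 in $\mathrm{Out}(S)$.

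* For $\ell=7$ we have $C_G(P)=PZ(G)$, and the proof of Corollary 2.6 applies to these characters.
* For $\ell=5$, Corollary 2.7 requires only the numerical AM equality for blocks of $G$ and $G.2$ with defect group $5^2$. This group is abelian, so the equality follows from [OAI] and [KR]. It is also a finite statement about known character tables, of the kind checked in [Br]; I have not carried out that computation.

**Sporadic groups, $\mathfrak A_7$ and the Tits group.** Here $|\mathrm{Out}(S)|\le2$. For the last two groups, the non-cyclic Sylow subgroups of odd order contain their centralisers, so Corollary 2.6 applies.

Let $S$ be sporadic. If $P$ is abelian, then $\ell\nmid|Z(G)|$. By Sambale [Sa], the blocks of $G$ and $G.2$ with abelian defect groups are isotypic to their Brauer correspondents, so Corollary 2.7 applies. If $P$ is non-abelian, the known local structure ([Wi], [GLS, §5.3]) gives $C_G(P)=Z(P)Z(G)$ unless $(S,\ell)=(J_4,3)$. So Corollary 2.6 applies, with that one exception.

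Finally, $J_4$ has trivial multiplier and trivial outer automorphism group, so only the numerical equality is needed. All other simple groups have now been treated at $\ell=3$. By [CS15, Prop. 2.5], the AM equality therefore holds for the 3-blocks of maximal defect of all proper subgroups of $J_4$.

Dade's ordinary conjecture holds for $J_4$ [AOW]. Consider its alternating sum for a block $B$ with defect group $P$, counting characters of $3'$-degree. Only chains normalised by a Sylow 3-subgroup contribute, and their classes correspond to the $N_G(P)$-classes of chains normalised by $P$. For each non-trivial chain we may replace its stabiliser by the normaliser of $P$ in that stabiliser. These terms cancel in pairs on adding or removing $P$ as the last member, except for the chain $1<P$. What remains is the AM equality for $B$.

This proves Theorem A, and with it Theorem B. For the last assertion of Theorem B, note that $N_X(P)$ is $\ell$-solvable. The $\ell'$-degree characters of its principal block are therefore exactly the irreducible characters trivial on $P'O_{\ell'}(N_X(P))$. ∎
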